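\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\theoremstyle{definition}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem*{remark}{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\vf}{\varphi}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\bD}{\mathbf D}
\newcommand{\bfe}{\mathbf e}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\sJ}{\mathsf J}

\title{THE DIFFUSION COEFFICIENT FOR THE LORENTZ GAS WITH NARROW TUNNELS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Take the close triangular packing of unit disks and open the contacts periodically, so that the traps between the disks communicate through gaps of order $\ep$. We prove that the motion of a billiard particle between the traps converges to a continuous time Markov chain, and we find its diffusion matrix up to $o(\ep^{4/3})$. It is that of a network in which a gap of width $w$ has conductance $w-\Gamma w^{4/3}$, with an explicit constant $\Gamma\approx0.34$. For the regular lattice this proves the formula of Machta and Zwanzig and gives its first correction.
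\end{abstract}

\section{Introduction}

The periodic Lorentz gas with finite horizon is one of the few mechanical systems for which diffusion has been proved \cite{BS,BSC}. Its diffusion coefficient is given by a series of correlations with no known closed form. In 1983 Machta and Zwanzig \cite{MZ} considered unit disks on a triangular lattice of spacing $2+\ep$. When $\ep$ is small, the particle stays for a long time in the trap between three disks. Treating the successive escapes as independent, they predicted the value
\[
D_{\rm MZ}(\ep)=\frac{\ep(2+\ep)^2}{\pi\big(\sqrt3(2+\ep)^2-2\pi\big)} .
\]
Simulations support this as $\ep\to0$ \cite{KD,GS}; see also the early discussion in \cite{Bu} and the survey \cite{De}. We know of no complete proof.

Dolgopyat and Wright \cite{DW} justified the analogous Markov approximation for expanding interval maps, and named billiards with narrow tunnels as a system to which it should extend. Later work includes other interval maps \cite{BK} and random maps \cite{MV}. There is also a theory of small holes cut in a fixed dispersing table \cite{DWY}. The problem of Machta and Zwanzig differs from these in two ways. First, closing the gaps creates cusps, and the limiting collision map mixes only polynomially \cite{CM,BCD}, so there is no spectral gap to perturb. (For this reason the variance of a general sum over collisions is expected to blow up; see \cite{B}, which reports on work of B\'alint, Chernov and Dolgopyat.) Second, the axis of each tunnel meets the opposite disk at a right angle, so a particle which has just passed through a gap is sent straight back towards it. Returns of this kind are excluded in \cite{DW}, and for interval maps a periodic hole changes the leading constant of the escape rate \cite{KL}.

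In this paper we prove that the prediction is correct, and that the returning particles produce the next term:
\begin{equation}\label{E:MZ}
D_\ep=D_{\rm MZ}(\ep)\big(1-\Gamma\ep^{1/3}+o(\ep^{1/3})\big),\qquad \Gamma\approx0.34 .
\end{equation}
This agrees with the observations of Klages and Dellago \cite{KD}, who found numerically that $D_{\rm MZ}$ is too large for small gaps and attributed the difference to backscattering. We allow unequal gaps, and we also prove convergence of the jump process.

We use standard pairs \cite{CD}, homogeneity strips and one-step expansion \cite{BSC,CMbook}, and a comparison of nearby curves in the spirit of \cite{DZ}. The work lies in making these tools uniform in $\ep$. For this we find an exact form of the adiabatic invariant of a cusp \cite{M,CM,BCD}, and a distortion bound that does not deteriorate along a series of short flights. The idea of studying metastability by showing that a resolvent is nearly constant on each trap appears in \cite{LMS,MV}.

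\section{Statement of the main results}

\subsection{The initial system and its perturbations}

The initial table is the complement of the unit disks centered on a triangular lattice of spacing $2$. Its components are congruent \emph{traps}, each with three cusps, perimeter $\pi$ and area $A_0=\sqrt3-\pi/2$. Fix a sublattice $\Lambda$ of finite index. For small $\ep>0$ we move the disks subject to two conditions.

\medskip
\noindent\textbf{(I)} \emph{Periodicity:} The centers are moved by a linear map $L_\ep=\mathrm{Id}+O(\ep)$, and then by displacements of size $O(\ep)$ which depend $\Lambda$-periodically on the disk.

\medskip
A \emph{gate} is the shortest segment between two neighboring disks. The gates divide the perturbed table into traps. We orient them: $e$ leads from the trap $e^-$ to the trap $e^+$, and $\bar e$ is its reverse.

\medskip
\noindent\textbf{(II)} \emph{All gates open:} The width of $e$ is $\ep_e=\beta_e\ep+o(\ep)$, with $\beta_e>0$.

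\medskip
Let $Q$ be the table modulo $L_\ep\Lambda$ and $|Q|$ its area. Sums over gates or traps are taken modulo this lattice. The particle has unit speed and position $q_t$ in the plane. No flight crosses two gates, so the horizon is finite.

A collision is described by the disk, the polar angle $r$ of the point on the disk, and the direction $\theta$ of the outgoing velocity. Put $\vf=\theta-r\in[-\pi/2,\pi/2]$. In these coordinates the collision space $\cM$ of $Q$ is independent of $\ep$. We identify a collision with the flight that follows it, and write $\tau$ for the length of that flight. The collision map $F=F_\ep$ preserves $d\mu=\cos\vf\,dr\,d\vf$, which we do not normalize. Beyond elementary billiard geometry, we need two known facts.

\begin{prop}\label{P:known}
(a) (\cite{R}; see also \cite{CM}.) $F_0$ is ergodic on each trap.

(b) (\cite{BS,BSC}, \cite[Chapter 7]{CMbook}.) Fix a small $\ep>0$ and a unit vector $v$. Then $t^{-1/2}v\cdot(q_t-q_0)$ converges in law to a centered normal variable of variance $2D_\ep(v)$. If $P_n$ is the point of the $n$th collision, then
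\[
4\pi|Q|\,D_\ep(v)=\lim_{n\to\infty}\frac1n\int\big(v\cdot(P_n-P_0)\big)^2d\mu .
\]
\end{prop}

\subsection{The main results}

Let $Y(t)$ be the trap of the plane which contains $q_t$.

\begin{thm}\label{T:jump}
Let the initial position be uniform in a given trap, and the initial direction uniform. As $\ep\to0$, the process $Y(t/\ep)$ converges in law, in the Skorokhod topology, to the Markov chain which crosses the gate $e$ at rate $\beta_e/(\pi A_0)$.
\end{thm}

Given conductances $w_e=w_{\bar e}>0$, define
\begin{equation}\label{E:network}
\bD(w;v)=\frac1{2\pi|Q|}\min_X\sum_e w_e\big(X(e^+)-X(e^-)\big)^2 .
\end{equation}
The sum is over oriented gates, and $X$ ranges over the functions on the traps of the plane with $X(i+k)=X(i)+v\cdot k$ for $k\in L_\ep\Lambda$. Next let $u_1=1$, $t_1=2$,
\begin{equation}\label{E:rec}
u_{n+1}=\sqrt{t_n^2+2t_nu_n-u_n^2}-t_n,\qquad t_{n+1}=t_n+2u_{n+1},
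\end{equation}
and set
\[
\sJ=\lim_{n\to\infty}u_n^2(t_n-u_n),\qquad \Gamma=\frac{\sJ^{-4/3}}{6-2\sqrt3}.
\]

\begin{thm}\label{T:main}
Let $w_e=\ep_e-\Gamma\ep_e^{4/3}$. Then for every unit vector $v$,
\[
D_\ep(v)=\bD(w;v)+o(\ep^{4/3}).
\]
In particular, \eqref{E:MZ} holds for the regular lattice of spacing $2+\ep$.
\end{thm}

\begin{remark}
Formula \eqref{E:network} is the usual variational formula for a reversible walk, so $D_\ep/\ep$ tends to the diffusion coefficient of the chain in Theorem~\ref{T:jump}. For the regular lattice the minimizer is the $v$-component of the center of the trap, which gives \eqref{E:MZ}. We shall see that $0\le\sJ-u_n^2(t_n-u_n)\le u_n^4/(4t_n)$. Taking $n=4$ gives $1.111<\sJ<1.115$ and $0.341<\Gamma<0.343$.
\end{remark}

Both theorems rest on three estimates which are uniform in $\ep$, Propositions \ref{P:gate}, \ref{P:growth} and \ref{P:match}. Section~\ref{S:prep} states them and draws some consequences. Theorem~\ref{T:jump} is proved in Section~\ref{S:jump} and Theorem~\ref{T:main} in Section~\ref{S:main}. Sections \ref{S:growth} and \ref{S:match} prove Propositions \ref{P:growth} and \ref{P:match}. Proposition~\ref{P:gate} is plane geometry and is left to Appendix~\ref{S:gate}.

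\section{Preparatory material}\label{S:prep}

Throughout, $\ep$ is small. Constants, including those implied by $\lesssim$ and $\asymp$, do not depend on it. Along an orbit we write $c_n=\cos\vf(F^nx)$ and $\tau_n=\tau(F^nx)$. An \emph{unstable curve} $W$ is a $C^2$ graph $r=r(\theta)$ with $0\le r'\le1/2$. Its length $|W|$ is the length of its $\theta$-interval. Smooth images of unstable curves are unstable; see \eqref{E:jacobi}.

\subsection{Passage through a gate}

Let $e$ be a gate between the disks $D_\pm$. Choose coordinates $(u,y)$ in which their centers are $(0,\pm(1+\ep_e/2))$. The \emph{axis} $y=0$ leads to two \emph{facing disks}, centered at $(\pm\sqrt3,0)+O(\ep)$. A \emph{series} is a maximal sequence of consecutive collisions with $D_\pm$, tangential contacts included. For such a collision, $g$ denotes its distance from the axis.

For small $\sigma$, let $E_e(\sigma)$ be the set of flights which leave the facing disk in $e^-$ towards the gate along a line
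\[
y=b+b'u,\qquad |b|\le\sigma^2,\quad |b'|\le\sigma .
\]
Put $E(\sigma)=\bigcup_eE_e(\sigma)$. Along an unstable curve of such flights $|db/d\theta|\asymp1$. Hence, for short unstable curves $W$,
\begin{equation}\label{E:size}
|W\cap E(\sigma)|\lesssim\sigma^2,\qquad \mu(E(\sigma))\lesssim\sigma^3 .
\end{equation}
For $x\in E(\sigma)$, let $N=N(x)\in[0,\infty]$ be the length of the series $Fx,\dots,F^Nx$.

\begin{prop}\label{P:gate}
There is $\sigma_0>0$ such that the following holds for $\sqrt\ep\le\sigma\le\sigma_0$.
\begin{itemize}
\item[(a)] Any two collisions of a series satisfy $g_k^2\le12g_n$. Among any $n$ consecutive ones, some collision has $g\lesssim\ep+n^{-2}$. Only the first and the last can be tangential. If the first has $g\le\sigma^2$, the flight leading to it lies in $E(C\sigma)$. The same holds in reversed time.
\item[(b)] Let $x\in E(\sigma)$ and $N<\infty$. Then $F^{N+1}x\in E(C\sqrt\sigma)$. If $N=0$, then $x\in E(C\sqrt\ep)$. If $N\ge1$, then $s=\sqrt{g_1}\le2\sigma$ and
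\[
\max_ng_n\lesssim s^2,\qquad c_1,c_N\lesssim s,\qquad c_n\gtrsim s\quad(1<n<N).
\]
If $N\ge2$, then also $\tau_{N-1}\asymp s$ and $c_{N-1}\lesssim s$.
\item[(c)] If all flights of an unstable curve $W\subset E(\sigma)$ end transversally on the same disk $D_\pm$, then each set $W\cap\{N\ge n\}$ is connected.
\item[(d)] Let $H_e$ be the set of $x\in E_e(\sigma_0)$ with $N<\infty$ which cross $e$ before the collision $F^{N+1}x$. Almost every crossing of $e$ arises in this way, each $x\in H_e$ gives exactly one, and
\[
H_e\subset E_e(C\ep^{1/3}),\qquad\mu(H_e)=2\ep_e .
\]
\item[(e)] Let $\nu_e$ be the restriction of $\mu$ to $F^{N+1}H_e$. Then $\nu_e(H_{\bar e})=(\Gamma+o(1))\ep_e^{4/3}$.
\end{itemize}
\end{prop}

It is convenient to register a crossing only when the particle leaves the tunnel. For $x\in H_e$ we call the flight $F^Nx$ a \emph{jump} and write $\bfe(F^Nx)=e$. For all other flights $\bfe=\emptyset$. Accordingly, we assign the collisions $Fx,\dots,F^Nx$ to the trap $e^-$, and every other collision to the trap which contains it. Let $\chi_i$ be the indicator of the collisions assigned to trap $i$. The assigned trap changes exactly at jumps.

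\subsection{Standard pairs}

The constants $\eta,\delta_0,A,A'$ below are chosen in Section~\ref{S:growth}. The \emph{core} $\cC$ is the set of nontangential collisions whose coordinate $r$ differs by more than $\sqrt\eta$ from the six contact directions of the initial packing. Its part in trap $i$ is $\cC_i$. Let
\[
\cA=\{F^kx:\ x\in\cC,\ k\ge0,\ F^jx\notin E(\eta)\text{ for }0\le j<k\}.
\]
Write $[f]$ for the H\"older seminorm with exponent $1/9$. An unstable curve $W\subset\cA$ is \emph{standard} if $|W|\le\delta_0$ and either $r'\equiv0$, or $r'>0$ and
\[
\int_J\frac{|r''|}{r'}\,d\theta\le A|J|^{1/9}\quad\text{for every subinterval }J.
\]
A \emph{standard pair} $\ell$ is a probability measure $\rho(\theta)d\theta$ on a standard curve, with $[\log\rho]\le A'$. Put $Z(\ell)=\sup\rho$. We take $\delta_0$ so small that $\sup\rho\le2\inf\rho$; then $1\le|W|Z(\ell)\le2$. A \emph{standard family} is a finite measure $\nu=\int\ell\,dP(\ell)$. It has mass $|\nu|$, and $Z(\nu)=\int Z(\ell)\,dP\ge|\nu|$. Its pairs shorter than $l$ have total mass at most $lZ(\nu)$.

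We move standard curves by \emph{steps} $G=F^n$ of two kinds. The \emph{ordinary step}, with $n=1$, is available if $W\cap E(\eta)=\emptyset$. The \emph{tunnel step}, with $n=N(x)+1$, is available if $W\subset E(2\eta)$. For small $\delta_0$ one of them is always available. Unless we say otherwise, we prefer the ordinary one.

\begin{prop}[Growth Lemma]\label{P:growth}
There are $\lam,\vartheta<1$ and $n_0$ with the following properties. Let $G$ be a step available for a standard pair $\ell$ on $W$. Up to a null set, $W$ splits into open subcurves $W_i$, on each of which the same disks are hit without tangencies, so that:
\begin{itemize}
\item[(a)] $G$ expands $W_i$ by at least $1/\lam$. The images form a standard family $G\ell$ whose densities satisfy $[\log\rho]\le A'-1$.
\item[(b)] $Z(G\ell)\le\vartheta Z(\ell)+C$. In a tunnel step with $W\subset E(\sigma)$ and $\sqrt\ep\le\sigma\le2\eta$, the pieces with $N\ge1$ contribute at most $C\sigma^{3/4}Z(\ell)+C$.
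\item[(c)] $\sum_{|W_i|<l}|W_i|\lesssim l^{1/13}$, and $|W\cap\{n>k\}|\lesssim e^{-\ep k/C}$.
\item[(d)] An ordinary step contains no jump, and no step passes over a collision in $\cC$. Among any $n_0$ successive generations of a piece, one lies in $\cC$.
\end{itemize}
Moreover $\mu|_{\cC}$ is a standard family with $Z\le C$.
\end{prop}

Two standard pairs $\ell,\tilde\ell$ are \emph{$d$-twins} if they lie on the same disk, have the same $\theta$-interval and the same density, and their values of $\sin\vf$ differ by at most $d$ for each $\theta$.

\begin{prop}\label{P:match}
There are $d_0,\gamma>0$ such that, for $d$-twins $\ell,\tilde\ell$ with $d\le d_0$, some step $G$ is available for both and
\[
G\ell=\sum_im_i\ell_i+\nu,\qquad G\tilde\ell=\sum_im_i(1+f_i)\tilde\ell_i+\tilde\nu .
\]
Here $\ell_i,\tilde\ell_i$ are $\lam d$-twins which have hit the same disks during the step,
\[
|f_i|\lesssim d^\gamma,\qquad[f_i]\lesssim1,\qquad\sum_im_iZ(\ell_i)\le\vartheta Z(\ell)+C,
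\]
and $\nu,\tilde\nu$ are standard families with mass $O(d^\gamma Z(\ell))$ and with $Z=O(Z(\ell))$.
\end{prop}

\subsection{Recovery and equidistribution}

Define the \emph{cost} of a step at a point by $\Pi=1_{\{\text{the step contains a jump}\}}+\ep^2n$. By \eqref{E:size} and Proposition~\ref{P:gate}(d), the part of a family $\nu$ which jumps in one step has mass $O(\ep^{2/3}Z(\nu))$. Use Proposition~\ref{P:growth}(c) and $\min(a,b)\le a^{1-q}b^q$. For any part $\Omega$ of the family and $1/4\le q\le1$, this gives
\begin{equation}\label{E:cost}
\int_\Omega n\,d\nu\lesssim\ep^{-1}\nu(\Omega)^{1-q}Z(\nu)^q,\qquad
\int_\Omega\Pi\,d\nu\lesssim\nu(\Omega)^{1-q}\big(\ep^{2/3}Z(\nu)\big)^q .
\end{equation}
Call a standard pair \emph{long} if $W\subset\cC$ and $|W|\ge\delta_1$, where $\delta_1$ is a small constant.

\begin{lem}\label{L:recover}
Any standard family $\nu$ can be iterated, stopping each piece at a suitable step, so that it becomes a family of long pairs. The integral of the total cost is $O\big(|\nu|^{1-q}(\ep^{2/3}Z(\nu))^q\big)$ for $1/4\le q\le1$.
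\end{lem}

\begin{proof}
Work in rounds. In one round we make a step and then continue each piece until it lies in $\cC$, which takes at most $n_0$ steps. Then we stop the long pieces. A round turns $Z(\ell)$ into at most $\vartheta Z(\ell)+Cn_0$. If $|W|<\delta_1$ and $\delta_1$ is small, this is at most $\vartheta'Z(\ell)$ with $\vartheta'<1$. So the part still running in round $j$ has $Z\lesssim(\vartheta')^jZ(\nu)$, and its mass tends to zero. Now sum \eqref{E:cost} over the steps.
\end{proof}

\begin{lem}\label{L:return}
The measure $\nu_e$ is a standard family with $Z\lesssim\ep^{1/3}$, and the tunnel step is available for it. After this step, Lemma~\ref{L:recover} turns it into a family $\nu_e^*$ of long pairs at a total cost $O(\ep^{11/8})$. The mass which makes a jump on the way from $\nu_e$ to $\nu_e^*$ is $O(\ep^{4/3})$.
\end{lem}

\begin{proof}
Cover $H_e$ by segments $\{r=\text{const},\ |b|\le C\ep^{2/3}\}$, with $r$ in an interval of length $O(\ep^{1/3})$. With the measure $\mu$ they form a standard family in $E_e(C'\ep^{1/3})$, of mass $O(\ep)$ and with $Z\lesssim\ep^{1/3}$. Make a tunnel step and keep the pieces that jump. These form $\nu_e$. By Proposition~\ref{P:gate}(b) they lie in $E_{\bar e}(C\ep^{1/6})$, so we may make a second tunnel step.

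By Proposition~\ref{P:growth}(b), the pieces with $N\ge1$ in both steps have $Z\lesssim\ep^{1/3+1/4+1/8}=\ep^{17/24}$. Apply Lemma~\ref{L:recover} to them with $q=1$. The other pieces have $Z\lesssim\ep^{1/3}$ and mass at most $2\mu(E(C\sqrt\ep))\lesssim\ep^{3/2}$. Apply the lemma to them with $q=1/4$. Both costs are $O(\ep^{11/8})$. The last claim follows from this and Proposition~\ref{P:gate}(e).
\end{proof}

A family of functions $\Psi=\Psi_\ep$ on $\cM$ is \emph{slow} if $\|\Psi\circ F-\Psi\|_{L^1(\mu)}\to0$.

\begin{lem}\label{L:equi}
Along a sequence $\ep\to0$, let $\Psi$ be slow, with each $\Psi_\ep$ bounded. Suppose that for some constant $C$:
\begin{itemize}
\item[(i)] for all $l,t,H>0$ we have $\limsup_{\ep\to0}\sup|\ell(f\Psi)|\le Ct$, where the supremum is over standard pairs with $|W|\ge l$ and functions with $|f|\le t$, $[f]\le H$;
\item[(ii)] $|\ell(\Psi)-\tilde\ell(\Psi)|\le Cd^{\gamma/4}Z(\ell)$ for all $d$-twins with $d\le d_0$.
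\end{itemize}
Then there are numbers $h_i$ such that, along a subsequence and for every $l>0$, $\ell(\Psi)\to h_i$ uniformly over standard pairs in $\cC_i$ with $|W|\ge l$.
\end{lem}

\begin{proof}
A closed rectangle $R\subset\cC$ in the coordinates $(r,\theta)$ is a union of standard segments $r=\text{const}$. So (i) gives $\limsup|\int_R\Psi\,dr\,d\theta|\le C|R|$. By a diagonal argument there are a subsequence and $h\in L^\infty(\cC)$ with $\int_R\Psi\to\int_Rh$ for every $R$. It follows that
\begin{equation}\label{E:weak}
\int_Rf_\ep\,(\Psi-h)\,dr\,d\theta\to0
\end{equation}
whenever the $f_\ep$ are bounded in H\"older norm on $R$. Indeed, cut $R$ into small rectangles and on each apply (i) to $f_\ep$ minus one of its values.

Let $f$ be smooth, with compact support in an open subset of $\cC$ which $F_0^k$ maps smoothly into $\cC$. Then $f\circ F^{-k}\to f\circ F_0^{-k}$ in $C^1$. Slowness and \eqref{E:weak} give $\mu(fh)=\mu(f\cdot h\circ F_0^k)$. Thus $h$ is invariant under the first return map of $F_0$ to $\cC$. By Proposition~\ref{P:known}(a), it equals a constant $h_i$ on $\cC_i$.

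Now take any pairs $\ell_\ep$ in $\cC_i$ with $|W|\ge l$. Passing to a further subsequence, we may assume that they lie on one arc of the core and that their endpoints converge. Fix a small $d$, and let $J$ be the limiting $\theta$-interval shortened by $4d$ at each end. By (i), conditioning $\ell_\ep$ on $J$ changes $\ell_\ep(\Psi)$ by $O(d/l)+o(1)$. Next replace $r(\theta)$ by $r(\theta)\pm t$, where $d/2\le t\le d$ and the sign points towards the farther end of the arc. This gives a $d$-twin, so by (ii) the change is $O(d^{\gamma/4}/l)$. Finally average over $t$ with a smooth probability density. The result has a density which is uniformly H\"older on $\{\theta\in J\}$ and is supported in a fixed compact subset of $\cC_i$. By \eqref{E:weak}, the integral of $\Psi$ against it tends to $h_i$. Let $d\to0$.
\end{proof}

\section{Convergence of the jump process}\label{S:jump}

Put $\bfe_n=\bfe\circ F^n$. Let $\Psi$ be a slow, uniformly bounded function of finitely many of $\bfe_0,\bfe_1,\dots$; their number may depend on $\ep$. Then Lemma~\ref{L:equi} applies. Condition (i) is trivial. For (ii), iterate Proposition~\ref{P:match}. Matched pieces record the same jumps at the same times, and the mass left unmatched at step $k$, including that due to the $f_i$, is $O((\lam^kd)^\gamma Z(\ell))$.

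Since $\mu(\bfe\ne\emptyset)=O(\ep)$, any bounded function of the lists of gates recorded in a fixed number of time intervals is slow. So is $\chi_i$.

\subsection{Tightness}

\begin{lem}\label{L:tight}
For fixed $\delta>0$, let $\Psi$ be the indicator that one of the first $\delta/\ep$ flights is a jump. Then $\nu_e(\Psi)\le C\ep(\delta+o(1))$.
\end{lem}

\begin{proof}
We have $\mu(\Psi)\le C\delta$, and $\mu|_\cC$ is a standard family with bounded $Z$. Hence $h_i\le C\delta$ along every subsequence given by Lemma~\ref{L:equi}. Thus $\ell(\Psi)\le C\delta+o(1)$ uniformly over long pairs. By Lemma~\ref{L:return}, $\nu_e(\Psi)\le\nu_e^*(\Psi)+O(\ep^{4/3})$.
\end{proof}

\subsection{Convergence of the finite dimensional distributions}

\begin{proof}[Proof of Theorem \ref{T:jump}]
Let $f=\tau$ or $f=1_\cC$. For $\ep=0$ its mean $\bar f$ is the same on all traps, and $\bar\tau=A_0$ by the mean free path formula. Since $F^j\to F_0^j$ almost everywhere, the ergodic theorem for $F_0$ gives
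\begin{equation}\label{E:LLN}
\Big\|\frac1k\sum_{j<k}f\circ F^j-\bar f\Big\|_{L^1}\to0
\end{equation}
when first $\ep\to0$ and then $k\to\infty$. Splitting into blocks, we get \eqref{E:LLN} for any $k=k(\ep)\to\infty$. It also follows that
\begin{equation}\label{E:slow}
\mu\big((f-\bar f)\Psi\big)\to0\quad\text{for every slow, uniformly bounded }\Psi .
\end{equation}

We first prove the Markov property in the limit. Fix $S$ and put $k=\lceil S/\ep\rceil$. Let $\Psi^-$ and $\Psi^+$ be slow, uniformly bounded functions of $\bfe_{-k},\dots,\bfe_{-1}$ and of $\bfe_0,\dots,\bfe_k$ respectively. Let $h_i$ be the numbers given by Lemma~\ref{L:equi} for $\Psi^+$.

Iterate the family $\mu|_\cC$. From all generations, collect the pieces which have made exactly $n$ collisions, and restrict them to $\cC$. This gives a standard family $\nu^{(n)}$, which equals $\mu|_{\cC\cap F^n\cC}$ because no step passes over the core. Each generation has bounded $Z$, so $\sum_{n<2k}Z(\nu^{(n)})\lesssim k$. For $n\ge k$, the function $\Psi^-$ is constant on each piece. Discard the pieces shorter than $l$, apply Lemma~\ref{L:equi}, and let $l\to0$. We obtain
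\[
\frac1k\sum_{n=k}^{2k-1}\mu\big(1_\cC\circ F^{-n}\cdot1_\cC\,\chi_i\Psi^-(\Psi^+-h_i)\big)\to0 .
\]
The two indicators of $\cC$ can be removed by \eqref{E:LLN} and \eqref{E:slow}. Taking $\Psi^-=1$ identifies $h_i$. Since every sequence $\ep\to0$ has such a subsequence,
\begin{equation}\label{E:markov}
\mu(\Psi^-\chi_i\Psi^+)=\mu(\Psi^-\chi_i)\frac{\mu(\chi_i\Psi^+)}{\mu(\chi_i)}+o(1).
\end{equation}

Let $\mathcal N$ count the jumps among $\delta/\ep$ consecutive flights. Lemma~\ref{L:tight} gives $\mu((\mathcal N-1)^+)\le C\delta^2+o(1)$. The number of jumps through $e$ has integral $2\beta_e\delta+o(1)$, and $\mu(\chi_i)\to2\pi$. So, given that the initial trap is $e^-$, the probability of a single jump, through $e$, is $\beta_e\delta/\pi+O(\delta^2)+o(1)$. The probability of two or more jumps is $O(\delta^2)+o(1)$. Apply \eqref{E:markov} to $S/\delta$ consecutive intervals, and let $\ep\to0$ and then $\delta\to0$. This shows that the jumps, at times $\ep n$, converge to those of the chain with rates $\beta_e/\pi$. Lemma~\ref{L:tight} gives tightness.

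It remains to pass to the flow. By \eqref{E:slow} we may replace the initial measure $\chi_i\mu$ by $\tau\chi_i\mu$. Up to normalization and an error $o(1)$, this is the measure in the theorem. By \eqref{E:LLN}, $n$ collisions take time $A_0n+o(1/\ep)$, and the longest wait between visits to $\cC$ is $o(1/\ep)$; both hold in probability, uniformly for $n\le S/\ep$. A crossing and its jump occur between the same two visits to $\cC$. The theorem follows.
\end{proof}

\section{Proof of Theorem \ref{T:main}}\label{S:main}

Let $X$ be a minimizer in \eqref{E:network}, and put $\kappa_e=X(e^+)-X(e^-)$. These numbers are bounded, because $w_e\asymp\ep$ and the minimum is $O(\ep)$. They satisfy
\begin{equation}\label{E:kirch}
\sum_{e:\,e^-=i}w_e\kappa_e=0\quad\text{for every trap }i.
\end{equation}
Let $\kappa(x)=\kappa_e$ if $\bfe(x)=e$, and $\kappa(x)=0$ if $x$ is not a jump. Then $\mu(\kappa)=0$, and $S_n=\sum_{j<n}\kappa\circ F^j=v\cdot(P_n-P_0)+O(1)$. For $z<1$ define the bounded function
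\[
\Phi_z=\sum_{n\ge0}z^n\kappa\circ F^n=(1-z)\sum_{n\ge1}z^{n-1}S_n .
\]
Expanding $\mu(S_n^2)$ in correlations gives
\[
\mu(\kappa^2)+2z\,\mu(\kappa\cdot\Phi_z\circ F)=(1-z)^2\sum_{n\ge1}z^{n-1}\mu(S_n^2).
\]
Fix $\ep$ and let $z\to1$. By Proposition~\ref{P:known}(b), the right side tends to $4\pi|Q|D_\ep(v)$, and $(1-z)\|\Phi_z\|_{L^2}\to0$. So we can choose $z=z(\ep)$ with $1-z\le\ep^2$, with $(1-z)\|\Phi_z\|_{L^1}\le\ep^2$, and with
\begin{equation}\label{E:GK}
4\pi|Q|D_\ep(v)=\sum_e\big(2\ep_e\kappa_e^2+2z\kappa_e\nu_e(\Phi)\big)+O(\ep^2).
\end{equation}
Here $\Phi=\Phi_z-\bar\Phi$, where $\bar\Phi$ is the $\mu$-average of $\Phi_z$ over $\cC$. Subtracting this constant does not affect \eqref{E:GK}, since $\mu(\kappa)=0$. We have
\begin{equation}\label{E:cohom}
\Phi=\kappa-(1-z)\bar\Phi+z\,\Phi\circ F,\qquad\|\Phi-\Phi\circ F-\kappa\|_{L^1}\le\ep^2 .
\end{equation}
Over one step, therefore, $\Phi=\phi+z^n\Phi\circ G$. The function $\phi$ is determined by the disks hit during the step, $|\phi|\lesssim\Pi$, and $1-z^n\le\Pi$. Put
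\[
M=\sup\{|\ell(\Phi)|:\ \ell\text{ is long}\}<\infty .
\]
Lemma~\ref{L:recover} gives, for every standard family and $1/4\le q\le1$,
\begin{equation}\label{E:apriori}
|\nu(\Phi)|\le|\nu|M+C|\nu|^{1-q}\big(\ep^{2/3}Z(\nu)\big)^q .
\end{equation}
In the tunnel step applied to $\nu_e$ we have $\phi=-\kappa_e1_{H_{\bar e}}+O(\ep^2n)$, and $\ep^2\nu_e(n)\lesssim\ep^{7/4}$ by \eqref{E:cost}. So Proposition~\ref{P:gate}(e) and Lemma~\ref{L:return} yield
\begin{equation}\label{E:nue}
\nu_e(\Phi)=-\Gamma\ep_e^{4/3}\kappa_e+\nu_e^*(\Phi)+(1+M)\,o(\ep^{4/3}).
\end{equation}
Also $|\nu_e^*(\Phi)|\le2\ep_eM$. Given the next lemma, \eqref{E:GK} and \eqref{E:nue} show that $4\pi|Q|D_\ep(v)=2\sum_ew_e\kappa_e^2+o(\ep^{4/3})$, which is Theorem~\ref{T:main}.

\begin{lem}
$M=o(\ep^{1/3})$.
\end{lem}

\begin{proof}
Suppose that $M\gtrsim\ep^{1/3}$ along some sequence. We apply Lemma~\ref{L:equi} to $\Psi=\Phi/M$. It is slow by \eqref{E:cohom}, since $\|\kappa\|_{L^1}=O(\ep)$.

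To check (i), let $|f|\le t$ and $[f]\le H$. Let $k\ge1$ be the least integer with $\lam^{k/9}H\le t$, and make $k$ steps. On each piece the transported function $f$ has seminorm at most $t$, so $[\log(2t+f)]\le1$. Write $f=(2t+f)-2t$. By Proposition~\ref{P:growth}(a), the image of $f\ell$ is a difference of two standard families of mass at most $3t$, with $Z\lesssim tZ(\ell)$. Use \eqref{E:cost} for the $k$ steps and then \eqref{E:apriori}, both with $q=1$:
\begin{equation}\label{E:signed}
|\ell(f\Phi)|\lesssim t\big(M+k\ep^{2/3}Z(\ell)\big).
\end{equation}
This implies (i).

To check (ii), apply Proposition~\ref{P:match}. The unmatched parts are bounded by \eqref{E:cost} and \eqref{E:apriori} with $q=3/4$. The function $\phi$ agrees on matched pieces, so its contributions there differ by $O(d^\gamma\ell(\Pi))$. The terms $\tilde\ell_i(f_i\Phi)$ are bounded by \eqref{E:signed} with $k\lesssim|\log d|$. Altogether,
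\[
|\ell(\Phi)-\tilde\ell(\Phi)|\le z\sum_im_i|\ell_i(\Phi)-\tilde\ell_i(\Phi)|+Cd^{\gamma/4}(M+\ep^{1/2})Z(\ell).
\]
Iterate this inequality. After $k$ iterations the twins are at distance $\lam^kd$, their total $Z$ is $O(Z(\ell))$, and the first term is at most $2z^k\sup|\Phi|$, which tends to zero. This proves (ii).

Lemma~\ref{L:equi} now provides numbers $h_i$. By the definition of $M$, $\max_i|h_i|=1$. Also $\sum_ih_i=0$. Indeed $\mu|_\cC(\Phi)=0$, the sets $\cC_i$ have equal measure, and by \eqref{E:apriori} the pairs of $\mu|_\cC$ shorter than $l$ contribute $O(l)+o(1)$ to $\mu|_\cC(\Psi)$.

By Lemma~\ref{L:return}, all but $O(\ep^{4/3})$ of the mass of $\nu_e^*$ lies in $e^+$. So \eqref{E:nue} becomes
\[
\nu_e(\Phi)=-\Gamma\ep_e^{4/3}\kappa_e+2\ep_eMh_{e^+}+o(\ep M).
\]
On the other hand, the invariance of $\mu$ and \eqref{E:cohom} give
\begin{align*}
\sum_{e:\,e^-=i}\big(\nu_{\bar e}(\Phi)-\nu_e(\Phi)\big)&=\mu\big((\chi_i\circ F-\chi_i)\,\Phi\circ F\big)\\
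&=\mu\big(\chi_i(\Phi-\Phi\circ F)\big)=\sum_{e:\,e^-=i}2\ep_e\kappa_e+O(\ep^2).
\end{align*}
Combining the last two displays with \eqref{E:kirch}, we find
\[
M\sum_{e:\,e^-=i}\ep_e(h_i-h_{e^+})=\sum_{e:\,e^-=i}w_e\kappa_e+o(\ep M)=o(\ep M).
\]
So $h$ is harmonic on the finite connected graph of traps with conductances $\beta_e$. It is therefore constant, and hence zero. This contradicts $\max_i|h_i|=1$.
\end{proof}

\section{Proof of Proposition \ref{P:growth}}\label{S:growth}

We choose first $\eta$, then $A$ and $A'$, and then $\delta_0$. Finally $\ep$ is taken small.

Let $g_*$ be a small multiple of $\eta^4$. By Proposition~\ref{P:gate}(a), a series containing a collision with $g<g_*$ stays outside $\cC$ and can be entered only through $E(\eta)$. So $\cA$ contains no such collision. In particular, points of $\cA$ are at distance at least $2\tau_*:=g_*$ from all other disks. A jump either starts at $g\lesssim\ep^{2/3}$ or lies in $E(C\sqrt\ep)$, so ordinary steps contain no jumps. By Proposition~\ref{P:gate}(b), a tunnel step ends in $\cC$. Its intermediate collisions are within $O(\eta)$ of the gate, hence outside $\cC$. Both kinds of step therefore end in $\cA$.

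A piece not contained in $\cC$ lies within $2\sqrt\eta$ of a gate. Its flights either continue a series or land near the middle of a facing arc, well inside $\cC$. A stretch of a series with $g\ge g_*$ has bounded length, by Proposition~\ref{P:gate}(a). This proves (d).

\subsection{Distortion}

Parametrize a curve by its initial direction $\theta$, and denote derivatives by dots. At the $n$th collision put $\Theta_n=(-1)^n\dot\theta_n$, $R_n=(-1)^n\dot r_n$, $\xi_n=c_nR_n$ and $\varsigma_n=\dot r_n\sin\vf_n$. Differentiating the equations of flight and reflection gives
\begin{equation}\label{E:jacobi}
\xi_{n+1}=\xi_n+\tau_n\Theta_n,\qquad\Theta_{n+1}=\Theta_n+2R_{n+1},\qquad\dot\tau_n=\varsigma_{n+1}-\varsigma_n .
\end{equation}
Thus unstable curves remain unstable, and
\begin{equation}\label{E:exp}
1+\frac{2\tau_n}{c_{n+1}}\le\frac{\Theta_{n+1}}{\Theta_n}\le1+\frac{2\tau_n+c_n}{c_{n+1}} .
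\end{equation}
We take $\lam=(1+2\tau_*)^{-1}$. We shall also use the signed distance from a fixed center to the line of flight $n$. Its derivative is $\pm(\xi_n+t\Theta_n)$, where $t$ is the distance along the line to the foot of the perpendicular.

Put $\sa_n=\dot\Theta_n/\Theta_n$ and $\sbb_n=(\dot\xi_{n+1}-\varsigma_{n+1}\Theta_n)/\xi_{n+1}$. Differentiate \eqref{E:jacobi}, and use $|\varsigma_n|\le R_n$ and $|\dot c_n|\le\Theta_n$. For $n\ge1$ we get
\begin{gather*}
\Big|\frac{\dot R_n}{R_n}-\sbb_{n-1}\Big|\le\frac{2\Theta_n}{c_n},\qquad
\Big|\sa_n-\frac{\Theta_{n-1}\sa_{n-1}+2R_n\sbb_{n-1}}{\Theta_n}\Big|\le\frac{4R_n}{c_n},\\
\sbb_n=\frac{\xi_n(\sbb_{n-1}-2\varsigma_n/c_n)+\tau_n\Theta_n\sa_n}{\xi_{n+1}} .
\end{gather*}
By \eqref{E:jacobi}, the expressions for $\sa_n$ and $\sbb_n$ are convex combinations. On a standard curve $\sa_0=0$ and $|\sbb_0|\le|r''|/r'+1/\tau_*$, with $0/0=0$. By induction, $\sa_n$ and $\sbb_n$ lie within $\Sigma_n=4\sum_{k=1}^nR_k/c_k$ of the segment between $0$ and $\sbb_0$. Hence
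\begin{equation}\label{E:dist}
|\sa_n|\le|\sbb_0|+\Sigma_n,\qquad
\Big|\frac d{d\theta}\log\frac{R_n}{\Theta_n}\Big|\le|\sbb_0|+2\Sigma_n+\frac{2\Theta_n}{c_n}.
\end{equation}
Consider a subcurve whose images have lengths $l_k$. Since $2R_k=\Theta_k-\Theta_{k-1}$,
\begin{equation}\label{E:tele}
\int\Sigma_n\,d\theta\le2\sum_{k=1}^n\frac{l_k-l_{k-1}}{\min c_k}.
\end{equation}
No lower bound on the intermediate flights has been used.

Call a subcurve \emph{homogeneous} if $l_k\le B\min c_k^{9/8}$ for $1\le k\le n$, where $B$ is a large constant independent of $\eta$. On any part of a homogeneous curve, the right side of \eqref{E:tele} is at most
\[
2B^{8/9}\sum_k(l_k-l_{k-1})\,l_k^{-8/9}\le18B^{8/9}l_n^{1/9}.
\]
Also $l_0\le\lam l_n$. By \eqref{E:dist}, the image satisfies the condition on $r''/r'$ with constant $\lam^{1/9}A+C'$. Its density $\rho/\Theta_n$ has logarithmic seminorm at most $\lam^{1/9}A'+A+C'$. Here $C'$ depends only on $B$ and $\tau_*$. Choose $A$ and then $A'$ so large that these constants are at most $A$ and $A'-1$. Then (a) holds for every partition into homogeneous curves whose images have length at most $\delta_0$.

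The \emph{strips of index} $k\ge1$ are the components of $\{(k+1)^{-8}<\cos\vf<k^{-8}\}$. An unstable curve in such a strip has length $O(k^{-9})$, as homogeneity requires. Cut the segments $r=\text{const}$ along the strips and into lengths at most $\delta_0$. For large $A'$ this presents $\mu|_\cC$ as a standard family with $Z\le C$.

We shall construct, for each step, a partition into homogeneous curves with
\begin{equation}\label{E:onestep}
\sum_i\frac{|W_i|}{|GW_i|}\le\frac{1+\lam}2 .
\end{equation}
We then cut images longer than $\delta_0$ into parts of length between $\delta_0/2$ and $\delta_0$. This gives
\[
Z(G\ell)\le e^{A'\delta_0^{1/9}}\Big(Z(\ell)\sum_i\frac{|W_i|}{|GW_i|}+\frac2{\delta_0}\Big),
\]
which proves the first claim of (b) for small $\delta_0$. The second follows in the same way from \eqref{E:tunnel} below.

\subsection{Ordinary steps}

Fix a small $c_*$, and let $\delta_0$ be much smaller. Consider a disk on which some flight of $W$ ends. The signed distance from its center to the line is strictly monotone along $W$ and varies by $O(\delta_0)$. So $F$ is smooth on a bounded number of subcurves.

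Suppose some flight ends on a disk $D$ with $c_1\ge c_*$. Then all lines of $W$ meet $D$ with cosine at least $c_*/2$. Any other disk can intercept only an end segment of $W$, and there $c_1\lesssim\sqrt{\delta_0}$. So the flights ending on $D$ form a single homogeneous curve, which contributes at most $\lam$ to \eqref{E:onestep}.

Whether or not there is such a curve, all other flights have $c_1\le c_*$. We cut their images along the strips. By \eqref{E:exp} they contribute $O(c_*^{7/8}/\tau_*)$, and \eqref{E:onestep} follows for small $c_*$. Those of index above $k$ have total length $O(k^{-8})$, and there are $O(k)$ other pieces. This implies (c).

\subsection{Tunnel steps}

Let $W\subset E(\sigma)$ with $\sigma\le2\eta$. Up to \eqref{E:tunnel}, implied constants are independent of $\eta$; we take $\delta_0$ so small that $\int_W|\sbb_0|\le1$. The signed distances to the centers of $D_\pm$ are monotone on $W$. Hence $\{N=0\}$ is a single homogeneous curve. Its flights are longer than $1$, so it contributes at most $1/3$ to \eqref{E:onestep}. The rest of $W$ consists of at most five curves to which Proposition~\ref{P:gate}(c) applies. On each of them $\{N>k\}$ is connected, and $F^k$ expands it by at least $(1+2\ep_e)^k$. This proves the second claim of (c), and shows that $N<\infty$ almost everywhere.

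Cut these curves along the strips at the first collision, then according to the value of $N$, and then along the strips at collision $N$. The pieces are homogeneous. Indeed $l_n\le l_N$ and $c_n\gtrsim c_N$ for $1<n<N$, while $c_{N+1}\ge1/2$.

Let $V$ be a curve produced by the first cut, with index $k$. On $V$ we have $s\gtrsim c_1\asymp k^{-8}$, so $k\gtrsim\sigma^{-1/8}$. Since $\sqrt g$ is a Lipschitz function of the collision point, $s$ varies by $O(k^{-9})$ on $V$. We may therefore treat $s$ as constant on $V$, up to a bounded factor. The map $F$ expands $V$ by at least a constant times $k^8$, so $|V|\lesssim k^{-17}$.

For each $n$, the set $V\cap\{N=n\}$ has at most two components. Those with $n=1$ contribute $O(k^{-8})$. Let $U$ be a component with $n\ge2$. As $c_n\lesssim s$, we have $|F^{n-1}U|\le|F^nU|\lesssim s$. Thus \eqref{E:dist}, \eqref{E:tele} and Proposition~\ref{P:gate}(b) show that $F^{n-1}$ has bounded distortion on $U$. By \eqref{E:exp}, collision $n$ expands by a factor $\asymp s/c_n$. Summing over the strips with $j^{-8}\lesssim s$, we get
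\begin{equation}\label{E:U}
\sum_{W_i\subset U}\frac{|W_i|}{|F^nW_i|}\lesssim\frac{|U|}{|F^{n-1}U|}\sum_j\frac{j^{-8}}s\lesssim s^{-1/8}\frac{|U|}{|F^{n-1}U|}.
\end{equation}
At most two components $U$ share an endpoint with $V$. For them the right side is $O(k\cdot k^{-8})$.

Consider any other $U$. At an endpoint of $\{N\ge n\}$ inside $V$ some collision is tangential, so there $N=n$ and $c_n=0$. This cannot happen at both ends of $U$, because $\vf_n$ is strictly monotone and $c_n$ is small. By Proposition~\ref{P:gate}(c), one end of $U$ is therefore an endpoint of $\{N\ge n\}$ and the other is an endpoint of $\{N\ge n+1\}$. At the latter $c_n\gtrsim s$. Consequently
\[
|F^{n-1}U|\gtrsim s^{-1}\int_Uc_n\,|d\vf_n|\gtrsim s .
\]
By \eqref{E:U}, these components together contribute $O(s^{-9/8}|V|)=O(k^{-8})$. Summing over $k\gtrsim\sigma^{-1/8}$ gives
\begin{equation}\label{E:tunnel}
\sum_{i:\,N\ge1}\frac{|W_i|}{|GW_i|}\le\sum_{i:\,N\ge1}\frac{|W_i|}{|F^NW_i|}\lesssim\sigma^{3/4}.
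\end{equation}
We fix $\eta$ so small that this is at most $1/6$. Then \eqref{E:onestep} holds.

It remains to prove the first claim of (c). By Proposition~\ref{P:gate}(a), \eqref{E:size} and the second claim,
\[
|W\cap\{N>k\}|\lesssim\min\big((\ep+k^{-2})^{1/2},e^{-\ep k/C}\big)\lesssim k^{-1/4}.
\]
The pieces whose first index exceeds $k$ have total length $O(k^{-8})$. By \eqref{E:tunnel}, those whose last index exceeds $k$ have total length $O(k^{-9})$. There are $O(k^3)$ pieces with $N$ and both indices at most $k$. Hence $\sum_{|W_i|<l}|W_i|\lesssim k^3l+k^{-1/4}$, and we take $k\asymp l^{-4/13}$. \qed

\section{Proof of Proposition \ref{P:match}}\label{S:match}

\begin{proof}
Use the coordinates $\theta$ and $p=\sin\vf$, in which $F$ preserves area. The curves $W,\tilde W$ are graphs of functions $p,\tilde p$. In $(r,\vf)$ they are $O(\sqrt d)$ apart. So either both miss $E(\eta)$ or both lie in $E(2\eta)$, and a common step is available.

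Put $\Delta=3d/\tau_*$. Take a piece $W_i$ with $|W_i|\ge d^{1/3}$, on which $G=F^n$. Let $U$ be its $\theta$-interval, and let $U^j$ be $U$ shortened by $j\Delta$ at each end. Let $\zeta:U\to[0,1]$ be smooth and compactly supported, with $|\dot\zeta|\le\tau_*/(2d)$. Consider the graphs $W^t$ of
\[
p_t=p+t\zeta(\tilde p-p),\qquad0\le t\le1 .
\]
On any graph $\xi_0=\sqrt{1-p^2}-\dot p$, and this is nonnegative on $W$ and $\tilde W$. By concavity, $\xi_0\ge-|\dot\zeta|d\ge-\tau_*/2$ on $W^t$. For small $d_0$, the flights of $W^t$ have length at least $\tau_*$. So $\xi_1>0$, and the smooth images of $W^t$ are unstable.

We claim that all points of $W^t$ hit the same $n$ disks as $W_i$, without tangencies. Otherwise there is a first $t>0$ for which some trajectory has a tangency; take the earliest tangency on that trajectory. The signed distance from that flight to the center of the touched disk has nonzero $\theta$-derivative. By the implicit function theorem, a tangency also occurs for slightly smaller $t$. This contradiction proves the claim.

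For $1\le k\le n$, the curves $F^kW^t$ and $F^kW_i$ are thus unstable and have the same endpoints. So they have the same length and the same range of $\vf$. Choosing $\zeta=1$ on $U^1$, we see that $\tilde W$ is homogeneous over $U^1$.

For $\theta\in U^1$, let $(T,P)(\theta,t)$ be the image of $(\theta,(1-t)p+t\tilde p)$ under $F^n$. Here $\xi_0\ge0$, so $|\partial_\theta T|\ge1/\lam$. Choose $\zeta$ equal to $1$ at $\theta$ and supported within $\Delta$ of it. Monotonicity along $W^t$ shows that $T(\theta,t)$ lies between the values $T(\theta\pm\Delta,0)$. Hence, for $\theta\in U^2$, there is a unique $\theta^t$ within $\Delta$ of $\theta$ such that $T(\theta^t,t)=T(\theta,0)$. By preservation of area,
\[
\Big|\frac d{dt}P(\theta^t,t)\Big|=\frac{|\tilde p-p|}{|\partial_\theta T|}\le\lam d .
\]
We match the part of $W$ over $U^2$ with the part of $\tilde W$ over $\{\theta^1:\theta\in U^2\}$. Their images are standard curves over the same interval $J$, at distance at most $\lam d$.

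Let $\rho_i,\tilde\rho_i$ be the unnormalized image densities on $J$, and $m_i=\int\rho_i$. Give both curves the density $\rho_i/m_i$. This defines $\ell_i$ and $\tilde\ell_i$, with $f_i=\tilde\rho_i/\rho_i-1$. The bound on $\sum_im_iZ(\ell_i)$ follows from Proposition~\ref{P:growth}(b).

For any subinterval $J'\subset J$, the two preimages differ by at most $\Delta$ at each end. So $|\int_{J'}(\tilde\rho_i-\rho_i)|\le2\Delta Z(\ell)$. Also $\rho_i\gtrsim m_i\gtrsim d^{1/3}Z(\ell)$ and $|J|\ge d^{1/3}/2$. If $|J'|=d^{1/3}/2$, the two integrals over $J'$ therefore have ratio $1+O(d^{1/3})$. Both densities have logarithmic seminorm at most $A'$. It follows that $|f_i|\lesssim d^{1/27}$ and $[f_i]\lesssim1$.

By Proposition~\ref{P:growth}(c), the unmatched part of either curve has length $O(d^{1/39}+\Delta d^{-1/3})$. So we may take $\gamma=1/39$. Intersect each unmatched part with the partition of its own curve and apply $G$. This gives the standard families $\nu,\tilde\nu$. Each of their pieces is either a whole element of the partition or is adjacent to the $i$th matched curve for some $i$. In the second case its unnormalized density is $O(m_iZ(\ell_i))$, because $G$ is smooth across the common endpoint. Each $i$ occurs at most twice in each family. Hence $Z(\nu)+Z(\tilde\nu)\lesssim Z(\ell)$.
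\end{proof}

\appendix
\section{Proof of Proposition \ref{P:gate}}\label{S:gate}

\begin{proof}
Write $\ep$ for $\ep_e$, and put $a=1+\ep/2$. The $n$th collision of a series takes place at $(\sin\alpha_n,\pm g_n)$, where $g_n=a-\cos\alpha_n$. Let $\psi_n$ be the angle between the following flight and the vertical direction pointing towards the other disk, counted positively towards increasing $u$. Put $\omega_n=\cos\psi_n$. With a suitable choice of sign for $\vf_n$, the law of reflection reads
\begin{equation}\label{E:refl}
\vf_n=\psi_{n-1}+\alpha_n=\psi_n-\alpha_n .
\end{equation}
Call a flight between $D_+$ and $D_-$ \emph{internal}. For such a flight $\omega_n>0$, and $\alpha_{n+1}-\alpha_n$ has the sign of $\psi_n$. Projection onto the normal to the flight gives
\begin{equation}\label{E:sines}
\sin\vf_n+\sin\vf_{n+1}=2a\sin\psi_n .
\end{equation}
Thus $\omega_n^2\ge1-a^{-2}\ge a-1$. By \eqref{E:refl}, $|\alpha_n|$ and $|\alpha_{n+1}|$ are at most $\pi/2-|\psi_n|$. So
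\begin{equation}\label{E:g}
g_n,\,g_{n+1}\le a-|\sin\psi_n|\le2\omega_n^2 .
\end{equation}
At a collision between two internal flights, \eqref{E:refl} gives
\begin{equation}\label{E:c}
c_n\ge c_n\cos\alpha_n=(\omega_{n-1}+\omega_n)/2>0 .
\end{equation}

An internal flight meets the axis at a point equidistant from the two centers. This point is at distance $g_n/\omega_n$ from one end of the flight and $g_{n+1}/\omega_n$ from the other. Put $J_n=2g_nc_n$. The law of cosines gives the exact identity
\begin{equation}\label{E:IJ}
I_n:=J_n+\frac{g_n^2}{\omega_n}=J_{n+1}+\frac{g_{n+1}^2}{\omega_n}=\omega_n(a^2-1+\hat u_n^2),
\end{equation}
where $\hat u_n$ is the abscissa of that point. Hence $J_n$ increases when $g_n$ decreases, and $I_n$ decreases when $\omega_n$ increases.

\medskip
\emph{Part (a).} Take a finite stretch of a series, and let $|\alpha_m|$ be minimal in it. To study the flights after $m$, we may assume by symmetry that $\alpha_{m+1}\ge0$. Then $\psi_m\ge0$, and by induction $\psi_n$ and $\alpha_{n+1}$ are nonnegative and nondecreasing for $n\ge m$. The same argument applies in reversed time. So as we move away from $m$ in either direction, $J$ decreases and $I$ increases. By \eqref{E:g} and \eqref{E:c}, $I_{n-1},I_n\le3J_n$ at a collision between two internal flights. Therefore
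\begin{equation}\label{E:sandwich}
\max J\le\min I,\qquad\max I\le3\min I .
\end{equation}
At either end of an internal flight $g^2\le I\le4g$. This gives $g_k^2\le12g_n$. Since $\psi_n-\psi_{n-1}=2\alpha_n$, a stretch of $n$ collisions has $(n-3)|\alpha_m|\le\pi/2$, so $g_m\lesssim\ep+n^{-2}$. The claim about tangencies follows from \eqref{E:c}.

Suppose a flight leaves $D_-$ at a point with small $g$, and $\omega>8\sqrt g$. After time $\sqrt g$ it would have $u^2\le6g$ and $y>7g\ge\ep/2+u^2$, so it would be inside $D_+$. Hence the flight leaving a series satisfies $-|\alpha|\le\omega\le8\sqrt g$. Its line has $|b'|\lesssim\sqrt g$ and $|b|\lesssim g$, and it ends on a facing disk. Time reversal completes (a).

\medskip
\emph{Part (b).} On $D_\pm$ we have $|y|\ge u^2/2$. So a line from $E(\sigma)$ meets them only where $|u|\le3\sigma$, and $g_1\le4\sigma^2$. If it misses both, then $|b+b'u|\le\ep/2+u^2$ for $|u|\le\sqrt\ep$, and $x\in E(C\sqrt\ep)$.

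Let $N\ge1$. By (a), all $g_n$ are small. The bounds on $\omega_0$ and $\omega_N$, with \eqref{E:refl}, give $c_1\lesssim\sqrt{g_1}$ and $c_N\lesssim\sqrt{g_N}$. If $N\ge2$, they and \eqref{E:g} also give $\omega_1\asymp\sqrt{g_1}$ and $\omega_{N-1}\asymp\sqrt{g_N}$. So $I_1\asymp g_1^{3/2}$ and $I_{N-1}\asymp g_N^{3/2}$, and \eqref{E:sandwich} shows that $g_N\asymp s^2$. By the monotonicity above, $g_n\lesssim s^2$ throughout, and $\omega_n\gtrsim s$ on internal flights. The remaining bounds follow from \eqref{E:refl}, \eqref{E:c} and $\tau_{N-1}=(g_{N-1}+g_N)/\omega_{N-1}$.

In every case the exit line stays within $O(\sigma)$ of the axis. After reflection in the facing disk we have $|b|,|b'|\lesssim\sigma$, so $F^{N+1}x\in E(C\sqrt\sigma)$.

\medskip
\emph{Part (c).} Suppose that $\{N\ge n\}$ is connected. The image of its interior under $F^n$ is an unstable curve; orient it so that $\psi_n$ increases. Then $\vf_{n+1}$ increases wherever the next flight is internal. A component of $\{N\ge n+1\}$ can therefore end inside the curve only with $\vf_{n+1}=\pi/2$, and there $\psi_n>0$ by \eqref{E:sines}. It can begin only with $\vf_{n+1}=-\pi/2$, and there $\psi_n<0$. Since $\psi_n$ increases, there is at most one component.

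\medskip
\emph{Part (d).} A point of $D_\pm$ visible from the gate has $\cos\alpha\ge1/(1+\ep)$, hence $g\le3\ep/2$. So a crossing flight either misses $D_\pm$ and lies in $E(C\sqrt\ep)$, or has an endpoint in a series to which (a) applies. Infinite series have measure zero, since they converge to the periodic orbit along the gate. After a crossing, $\alpha$ and $\psi$ have the same sign and keep it, so the gate is crossed only once. Thus $\mu(H_e)$ is the flux through the gate, which is $2\ep$.

If the crossing flight $k$ is internal, then $|\hat u_k|\le\ep/(2\omega_k)$. By \eqref{E:IJ} and $\omega_k^2\ge\ep/2$, we get $I_k\le\ep+O(\ep^{3/2})$. If it is not internal, then $s\lesssim\sqrt\ep$. In both cases
\begin{equation}\label{E:pass}
s^3\lesssim\ep\quad\text{and}\quad\max J\le\ep+O(\ep^{3/2}).
\end{equation}
With (a), this gives $H_e\subset E_e(C\ep^{1/3})$.

\medskip
\emph{Part (e).} If a finite series does not cross, then $\psi$ changes sign at some collision $k$. There $|\vf_k|\le|\alpha_k|$, so
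\begin{equation}\label{E:back}
\min I\ge J_k\ge2(a-\cos\alpha_k)\cos\alpha_k\ge\ep .
\end{equation}

Consider entering lines for which $b\ep^{-2/3}$ has a nonzero limit and $b'=o(\ep^{1/3})$. Put $\sigma=\sqrt{2|b|}$. In the coordinates $(u/\sigma,y/\sigma^2)$ the walls converge to the parabolas $y=\pm u^2/2$. The line converges to a horizontal one which meets a wall at $|u|=1$. In the limit, the distances $u_n$ of the collisions from the gate and the absolute slopes $t_n$ satisfy
\[
t_n=t_{n-1}+2u_n,\qquad t_n(u_n-u_{n+1})=(u_n^2+u_{n+1}^2)/2,\qquad t_0=0 .
\]
This is \eqref{E:rec}. All these collisions are transversal and $0<u_{n+1}<u_n$. So for each fixed $n$,
\[
\sigma^{-3}J_n\to u_n^2(t_n-u_n),\qquad\sigma^{-3}I_n\to u_n^2(t_n-u_n)+\frac{u_n^4}{4t_n}.
\]
By \eqref{E:IJ}, the first limit increases with $n$ and the second decreases. They differ by at most $1/(8n)$, because $t_n\ge2nu_n$. Hence both converge to $\sJ$. By \eqref{E:pass} and \eqref{E:back}, for small $\ep$ a finite series crosses if $\lim\sJ\sigma^3/\ep<1$, and does not cross if this limit exceeds $1$. The threshold is therefore $|b|=\frac12(\ep/\sJ)^{2/3}$.

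On the facing disk in $e^+$, measure $r$ from the direction of the gate. By time reversal, $\nu_e(H_{\bar e})$ is the measure of the set of $(r,\vf)$ for which both $(r,\vf)$ and $(r,-\vf)$ lie in $H_{\bar e}$. On this set $r,\vf=O(\ep^{1/3})$. Up to a common sign, the two intercepts are
\[
b^\pm=\sin r+(\sqrt3-\cos r)\tan(r\pm\vf)+O(\ep)=\sqrt3\,r\pm(\sqrt3-1)\vf+O(\ep).
\]
Since $b^\pm=O(\ep^{2/3})$, in fact $r$, $\vf$ and both slopes are $O(\ep^{2/3})$. Divide $r$ and $\vf$ by $\ep^{2/3}$. The rescaled sets are bounded. Along any sequence $\ep\to0$, their indicators converge almost everywhere to that of the parallelogram
\[
|\sqrt3\,r\pm(\sqrt3-1)\vf|<\tfrac12\sJ^{-2/3}.
\]
Its area is $\sJ^{-4/3}/(6-2\sqrt3)=\Gamma$, and (e) follows by dominated convergence.
\end{proof}

\end{document}
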